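\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\let\eps=\varepsilon
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sp}{\mathbb S^{d-1}}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Diffusion for Poisson Lorentz gases]
{Diffusion at fixed density for Poisson Lorentz gases in dimension three and higher.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the invariance principle, with a positive diffusion coefficient, for a billiard particle in $\R^d$, $d\ge3$, among Poisson distributed, freely overlapping scatterers of small fixed density. The scatterers are unit balls mixed with an arbitrarily small positive proportion of tiny convex lenses. We also prove ergodicity at every density, with or without lenses.
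\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setup.}
Let $d\ge3$ and $0<\alpha\le1/200$. Write $B(z)$ for the closed unit ball of $\R^d$ centred at $z$. The \emph{lens} with centre $z$ and axis $u\in\Sp$ is
$$\Lambda(z,u)=B(z+u\cos\alpha)\cap B(z-u\cos\alpha).$$
It is a strictly convex body of diameter $2\sin\alpha$ with a sharp rim. The configuration $\omega$ of scatterers consists of a Poisson process of unit balls of intensity $\rho>0$ and an independent Poisson process of uniformly oriented lenses of intensity $\rho'\ge0$. Let $Q$ be the complement of the union of the scatterers. The billiard flow $\Phi_t(x)=(q(t),v(t))$ on $Q\times\Sp$ preserves the Liouville measure $\mu$. If $\rho+\rho'$ is small, then $Q$ has a unique unbounded component $Q_\infty$.

For periodic scatterers, the correlation function
$$C_t(f,g)=\int f\cdot g\circ\Phi_t\,d\mu$$
is governed at large times by a Gaussian density of width $\sqrt t$. Our aim is to show that this Gaussian law survives when nothing is left of the periodicity. Call the gas \emph{diffusive} if there is a constant $\sigma>0$ such that, for every $f\in L^1(\R^d\times\Sp)$ and every bounded continuous $F$ on $C([0,1],\R^d)$,
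\begin{equation}\label{IP}
\int_{Q_\infty\times\Sp} f\cdot\Big[F\Big(\frac{q(t\,\cdot)-q(0)}{\sqrt t}\Big)-\E F(\sigma\mathcal W)\Big]\,d\mu\ \longrightarrow\ 0
\quad\text{in probability}
\end{equation}
as $t\to\infty$. Here $\mathcal W$ is a standard Brownian motion. In particular, \eqref{IP} gives the limit of $C_t(f,G(q/\sqrt t))$ for bounded continuous $G$. Averaged over $\omega$, it gives the invariance principle for a particle started from the origin in a uniform direction, conditioned on $0\in Q_\infty$.

Our main result, Theorem \ref{MAIN}, is that \emph{the gas is diffusive whenever $0<\rho'\le\rho\le\rho_0(d)$}. We stress that
\begin{itemize}
\item the density is fixed, and the only limit is $t\to\infty$;
\item the dynamics is deterministic;
\item no restriction is placed on the geometry: long free flights, corners, near-cusps and almost closed cavities all occur;
\item the threshold $\rho_0$ does not depend on $\rho'$ or $\alpha$, so the lenses can be as rare and as small as we wish.
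\end{itemize}
We do not settle the case $\rho'=0$ of balls alone. The lenses enter only in the moment bound of Section \ref{sec:tail}, and all the other steps are proved for $\rho'\ge0$. We also do not obtain almost sure convergence in \eqref{IP}, or the local asymptotics of $C_t(f,g)$ for fixed $g$.

\subsection{Related results}
The invariance principle for the planar periodic Lorentz gas with finite horizon is due to Bunimovich and Sinai \cite{BS}. For that model much finer results are available: the local limit theorem \cite{SV}, and the expansion of $C_t(f,g)$ to all orders by Dolgopyat, N\'andori and P\`ene \cite{DNP}, which is the starting point of this work. They rest on Fourier analysis over the lattice and on Young towers \cite{Y}. The invariance principle was extended to local perturbations of periodic tables in \cite{DSV}. For uniformly regular aperiodic planar tables, recurrence implies ergodicity \cite{Le} and the K-property \cite{CL}. The recent survey \cite{DL} lists diffusion in the absence of periodicity as open.

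For Poisson scatterers, the Boltzmann--Grad limit was obtained in \cite{Ga,Sp,BBS}. The closest result to ours is that of Lutsko and T\'oth \cite{LT}. They prove an invariance principle for balls in $\R^3$ when $\rho\to0$ and the number of collisions is $o(\rho^{-2}|\log\rho|^{-2})$, and they single out the limit at fixed density as the central open problem.

We borrow several ideas. The use of the convexity of the length functional goes back to \cite{BFK}, and the determinant formula of Appendix \ref{appA} is of Hill type, see \cite{MM}. Regenerative representations of Gibbs measures appear in \cite{La,OV}. The limit theorem for reversible chains is that of \cite{KV,DFGW}. Revealing the scatterers along the trajectory is as in \cite{LT}. Section \ref{sec:erg} follows the strategy of Sinai and Chernov \cite{SC}, with algebraicity used as in \cite{BCST}. What is specific to our proof is that it needs no growth lemma and no bound on the complexity of the singularities. The unexplored part of the Poisson process takes their place.

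\subsection{Layout of the paper.}
In Section \ref{sec:abs} we find an exactly reversible Markov chain inside the billiard dynamics. Theorem \ref{GEN} deduces \eqref{IP} from three assumptions and gives a formula for $\sigma$. In Section \ref{sec:poisson} we state the main theorem, check two of the assumptions and show that $\sigma>0$. The remaining assumption, ergodicity, is proved in Section \ref{sec:erg}. Two computations are postponed to the appendices.

\section{Abstract results.}\label{sec:abs}

In this section $\rho>0$ and $\rho'\ge0$ are arbitrary.

\subsection{Notations}
Except in Section \ref{sec:erg}, the constants $c,C>0$ depend only on $d$, while $c_*,C_*$ may depend on all the parameters.

A ball has one \emph{face} and a lens has two. Each face lies on a unit sphere enclosing the scatterer, and we name the face by the centre $a$ of this sphere. Let $M$ be the set of $(q,v)$ such that $q\in\partial Q$ lies on exactly one face and $\la v,n\ra>0$, where $n=q-a$. The collision map $T$ preserves $d\nu=\la v,n\ra\,dq\,dv$, and so does time reversal. (That the dynamics is defined almost everywhere is part of Lemma \ref{leaves}.)

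Along a trajectory we denote by $a_i$, $q_i$, $n_i$, $v_i$ the face, the point, the normal and the outgoing velocity of the $i$-th collision. Thus
\begin{equation}\label{law}
q_{i+1}-q_i=\tau_iv_i,\qquad v_i-v_{i-1}=c_in_i,\qquad c_i=2|\la v_i,n_i\ra| .
\end{equation}
The sequence $(a_i)$ is the \emph{itinerary}, and $[q_i,q_{i+1}]$ is \emph{link} $i$. The \emph{margin} $m_i$ of this link is the minimum of the following numbers: $1$, $\tau_i$, $c_i$, $c_{i+1}$, the distances from $q_i$ and $q_{i+1}$ to the rims of their own scatterers, and the distance from the link to the scatterers other than the two it joins. A trajectory is \emph{regular} if all its margins are positive.

For a translation invariant set $A$ of pairs $(\omega,x)$ put
$$\hat\nu(A)=\E\,\nu\{x\in M:\ (\omega,x)\in A,\ \text{the scatterer of $x$ has its centre in }[0,1)^d\}.$$
By stationarity, $\hat\nu$ is a finite $T$-invariant measure on pairs modulo translations, and $\hat\nu(\tau_0)<\infty$. By the Mecke formula \cite{LP}, it is obtained by adding a scatterer centred at the origin to $\omega$ and choosing $x$ on the uncovered part of its boundary. We have
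\begin{equation}\label{margin}
\hat\nu(m_0<\eps)\le C_*\eps .
\end{equation}
For $c_0$, $c_1$ and the rims this follows from the form and the invariance of $\nu$. For the other two quantities, apply the Mecke formula: the scatterers which come within $\eps$ of a segment of length $\tau\ge0$ without meeting it have intensity at most $C_*\eps(1+\tau)$.

\subsection{Trajectories with a common itinerary}
Given faces $a_0,\dots,a_N$, a \emph{minimizer} is a polygonal line with vertices $q_i\in B(a_i)$ which is shortest among those with the same endpoints. Minimizers exist, and the problem is convex. So a polygonal line is a minimizer if and only if the first two equations of \eqref{law} hold with $n_i=q_i-a_i$ and some $\tau_i,c_i\ge0$, $|v_i|\le1$, where $\tau_i=0$ unless $|v_i|=1$, and $c_i=0$ unless $|n_i|=1$. In particular, regular trajectories are minimizers. We write $\Delta$ for the difference between two trajectories.

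\begin{lemma}\label{contr}
Let $y=(q_0,\dots,q_N)$ be a regular trajectory and $y'$ a minimizer with the same itinerary. Put $\lambda_j=1+\sqrt{c_j\tau_j}$, computed along $y$. Then for $0<i<N$
$$|\Delta q_i|^2\le\frac{16}{c_i}\max\Big(\prod_{0<j<i}\lambda_j^{-1},\prod_{i<j<N}\lambda_j^{-1}\Big).$$
If $\Delta q_N=0$, the second product can be omitted. If also $\Delta q_0=0$, then $y'=y$.
\end{lemma}

\begin{proof}
Let $A_i=\la\Delta q_i,\Delta v_{i-1}\ra$ and $A_i^+=\la\Delta q_i,\Delta v_i\ra$. These numbers lie in $[-4,4]$. If $|n|=1\ge|n'|$, then $\la n-n',n\ra\ge|n-n'|^2/2$. Hence
\begin{align*}
A_i^+-A_i&=\la n_i-n_i',c_in_i-c_i'n_i'\ra\ge c_i|\Delta q_i|^2/2,\\
A_{i+1}-A_i^+&=\la v_i-v_i',\tau_iv_i-\tau_i'v_i'\ra\ge\tau_i|\Delta v_i|^2/2 .
\end{align*}
So $A_j\le A_j^+\le A_{j+1}$ and $A_{j+1}-A_j\ge\sqrt{c_j\tau_j}\,|A_j^+|$. It follows that $|A_j|\ge\lambda_j|A_{j+1}|$ when $A_{j+1}\le0$, and that $A_{j+1}\ge\lambda_jA_j$ when $A_j\ge0$. Therefore
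$$A_i\ge-4\prod_{0<j<i}\lambda_j^{-1},\qquad A_{i+1}\le4\prod_{i<j<N}\lambda_j^{-1},$$
which gives the estimate. If $\Delta q_N=0$, then $A_{i+1}\le A_N=0$. If also $\Delta q_0=0$, all the $A_i$ vanish.
\end{proof}

Fix $\ell\ge\ell_0(d)$, where $\ell_0(d)$ is large. Collision $j$ is a \emph{turn} if $a_{j-1},a_j,a_{j+1}$ are balls, $|a_{j\pm1}-a_j|\ge\ell$, and the unit vectors along $a_j-a_{j-1}$ and $a_{j+1}-a_j$ differ by at least $1/10$. The turn is \emph{symmetric} if $a_{j-1}=a_{j+1}$. For any minimizer through these three balls, $v_{j-1}$ and $v_j$ are within $C/\ell$ of the two unit vectors. So $c_j\ge1/20$, $\lambda_j\ge\ell^{2/5}$, and $q_j$ lies on the sphere and is determined up to $C/\ell$. Lemma \ref{contr} then gives
\begin{equation}\label{turns}
|\Delta q_i|\le4c_i^{-1/2}\ell^{-k/5}
\end{equation}
if there are $k$ turns in $(0,i)$, and either there are $k$ turns in $(i,N)$ or $\Delta q_N=0$. If $i$ is itself a turn, then \eqref{turns} holds with $k=1$.

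Regular trajectories $y=(q_0,\dots,q_N)$ with a given itinerary are parametrized by their endpoints. Define $D(y)$ by $d\nu=D(y)\,dq_0\,dq_N$. The next lemma is proved in Appendix \ref{appA}.

\begin{lemma}\label{dist}
Let $y$ and $y'$ be as in Lemma \ref{contr}, and put $\delta_i=|\Delta q_i|+|\Delta q_{i+1}|$.
\begin{enumerate}
\item[(a)] If $q_i',q_{i+1}'$ lie on their spheres and $\delta_i\le cm_i^2$, then $m_i'\ge m_i/2$. If $q_0',q_N'$ lie on their spheres and $\Theta:=\sum_i\delta_im_i^{-3}\le c$, then $y'$ is regular and $|\log D(y')/D(y)|\le C\Theta$.
\item[(b)] If collision $j$ splits $y$ into $y^-$ and $y^+$, then
$$D(y)=D(y^-)D(y^+)/\det S_j(y),$$
where $S_j(y)$ is a quadratic form with $c_j\le S_j(y)\le c_j+\tau_{j-1}^{-1}+\tau_j^{-1}$.
\item[(c)] Let $\tilde y$ be the part of $y$ which ends, on each side of $j$, one collision beyond the $k$-th turn, $k\ge1$. Then $S_j(y)\le S_j(\tilde y)\le(1+2^{1-k})S_j(y)$.
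\item[(d)] If all $c_i\ge1/20$ and all $\tau_i\in[\ell/2,5\ell]$, then $D(y)\ge(c\ell^{1-d})^N$.
\end{enumerate}
\end{lemma}

\subsection{Junctions and bridges}
By Poincar\'e recurrence for $\hat\nu$, almost every trajectory with one turn has a two-sided infinite sequence of turns $t_j$. \emph{Block} $j$ consists of the links $t_j\le i<t_{j+1}$. Its \emph{cost} is $G_j=\sum m_i^{-4}$. Since $G_j^{1/5}\le\sum m_i^{-4/5}$, Kac's formula and \eqref{margin} give
\begin{equation}\label{cost}
\hat\nu(t_0=0,\ G_j>r)\le C_*r^{-1/5}\qquad(j\in\Z).
\end{equation}
Put $\gamma=\ell^{1/100}$. For $k\ge0$, block $j$ is \emph{$k$-safe} if its cost is at most $\gamma^{k+1}$ for \emph{every} regular trajectory having the same itinerary from collision $t_{j-k}-1$ to collision $t_{j+k+1}+1$. Given $\omega$, this is a property of a finite word. A $k$-safe block is $(k+1)$-safe.

Call two balls \emph{clear} if their convex hull is at distance at least $1$ from all other scatterers. We shall use two criteria.
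\begin{enumerate}
\item[(S1)] A block made of a single link between clear balls is $0$-safe.
\item[(S2)] If $k\ge1$ and $G_j\le\gamma^{k+1}/16$, then block $j$ is $k$-safe.
\end{enumerate}
In (S1) the cost is at most $20^4\le\gamma$. In (S2), \eqref{turns} gives $\delta_i\le8m_i^{-1/2}\ell^{-k/5}\le cm_i^2$ on the block, and Lemma \ref{dist}(a) applies.

A symmetric turn $t_j$ is a \emph{junction} if for all $k\ge0$
\begin{itemize}
\item block $j+k$ is $k$-safe (the \emph{future condition}), and
\item block $j-1-k$ is $k$-safe (the \emph{past condition}).
\end{itemize}
Its \emph{state} is $s=(a_{t_j},a_{t_j+1})$, and we regard $s$ as located at $a_{t_j}$. The future condition involves only $(a_i)_{i\ge t_j-1}$, and the past condition only $(a_i)_{i\le t_j+1}$. All junctions with a given state take place within $C/\ell$ of each other and have margins at least $\gamma^{-1/4}$, so they belong to the same component of $Q$. Let $R\subset M$ be the set of points with a junction at time $0$.

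An \emph{arc} is a finite word which begins and ends with the three letters of a symmetric turn, has blocks $0,\dots,n-1$, and whose $k$-th block is $\min(k,n-1-k)$-safe for each $k$. This can be read off from the word itself. Monotonicity of safety has the following consequence. \emph{Two symmetric turns are both junctions if and only if the first satisfies the past condition, the word between them is an arc, and the second satisfies the future condition.}

A \emph{bridge} is an arc which is not a concatenation of two arcs. So the words between consecutive junctions are bridges. For a chain $A=\fb_1\cdots\fb_n$ of bridges with matching states, let $[A]$ be the set of $x\in R$ whose next $n$ bridges are $\fb_1,\dots,\fb_n$, and let $W(A)=\nu[A]$. For the empty chain at $s$, this is the measure $\pi(s)$ of the junctions with state $s$. All these notions are invariant under time reversal.

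\begin{lemma}\label{four}
Let $A,A',E,B,B'$ be chains, possibly empty, such that $AEB$ and $A'EB'$ are defined. If $E$ has $n$ bridges, then, with $\theta=2^{-1/4}$,
$$W(AEB')\,W(A'EB)\ge e^{-C\theta^n}\,W(AEB)\,W(A'EB').$$
\end{lemma}

\begin{proof}
Put $k=\lfloor n/2\rfloor$ and move the origin of time to the junction after the $k$-th bridge of $E$. Take $x\in[AEB]$ and $y\in[A'EB']$. Their itineraries agree from $t_{-k}-1$ to $t_k+1$, and both satisfy $G_j\le\gamma^{|j|+1}$.

Let $N$ be large. Let $z$ be the minimizer from $q_{-N}(x)$ to $q_N(y)$ with the itinerary of $x$ on $[-N,0]$ and that of $y$ on $[0,N]$. Define $z'$ by exchanging $x$ and $y$. Apply \eqref{turns} to $y$ and $z$ on $[t_{-k}-1,N]$. For the halves $y^+,z^+$ on $[0,N]$ we get
$$\Theta\le8\sum_{j\ge0}\gamma^{j+1}\ell^{-\max(1,j+k)/5}\le\ell^{-1/10}2^{-k}.$$
The same bound holds for the other three pairs of halves. By Lemma \ref{dist}(a,b), $z$ and $z'$ are regular and
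$$\frac{D(z)D(z')}{D(x)D(y)}=e^{O(2^{-k})}\,\frac{\det S_0(x)\det S_0(y)}{\det S_0(z)\det S_0(z')}.$$

The four forms $S_0$ lie between $1/20$ and $3$. If $k\ge4$, truncate the four trajectories as in Lemma \ref{dist}(c), at $\lfloor k/2\rfloor-1$ turns. Every remaining collision has at least $k/2$ common turns on each side. So the truncated trajectories satisfy $\Theta\le Ck\gamma^{k/2+1}\ell^{-k/10}\le c2^{-k}$. By (a), (b) and (c), the four determinants agree up to a factor $e^{O(2^{-k/2})}$. The displayed ratio is therefore $e^{O(\theta^n)}$.

The map $(x,y)\mapsto(z,z')$ is injective. In endpoint coordinates it is a permutation, so this ratio is its Jacobian with respect to $\nu\otimes\nu$. Let $[AEB']_N$ be the set of points whose itinerary shows the word $AEB'$ at the right place and violates neither the past condition at its start nor the future condition at its end, as far as these can be read on $[-N,N]$. Then $z\in[AEB']_N$ and, likewise, $z'\in[A'EB]_N$. These sets decrease to $[AEB']$ and $[A'EB]$ modulo null sets. Let $N\to\infty$.
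\end{proof}

\subsection{A general result}
Suppose that $Q$ has a unique unbounded component, and let $M_\infty\subset M$ be its collision space. For $x\in R$, let $\diam(x)$ be the diameter of the trajectory of $x$ up to the next junction.

\begin{theorem}\label{GEN}
Assume that
\begin{enumerate}
\item[(A1)] $T$ is ergodic on $(M_\infty,\hat\nu)$;
\item[(A2)] $\hat\nu(R\cap M_\infty)>0$;
\item[(A3)] $\int_R\diam^2\,d\hat\nu<\infty$.
\end{enumerate}
Then \eqref{IP} holds with $\sigma\in[0,\infty)$ given by
\begin{equation}\label{var}
\sigma^2\int_{M_\infty}\tau_0\,d\hat\nu=\inf_g\ \E\sum_{s\in[0,1)^d}\sum_{s'}\fc(s,s')\big(\la s'-s,e_1\ra+g(s')-g(s)\big)^2 .
\end{equation}
Here $s,s'$ are states in $Q_\infty$, and $g$ ranges over bounded translation invariant functions of $(\omega,s)$. The $\fc(s,s')=\fc(s',s)$ are stationary conductances such that $\fc(s,s')\ge cW(\fb)$ for every bridge $\fb$ from $s$ to $s'$.
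\end{theorem}

\begin{proof}
{\bf Step 1: Renewals.}
Discard the bridges with $W=0$. By Lemma \ref{four}, every chain of the remaining ones has $W>0$, and for $n\ge2$
$$V(\fb_1\cdots\fb_n):=C_0\theta^n+\log\frac{W(\fb_1\cdots\fb_n)\,W(\fb_2\cdots\fb_{n-1})}{W(\fb_1\cdots\fb_{n-1})\,W(\fb_2\cdots\fb_n)}\in[0,2C_0\theta^n]$$
with a suitable $C_0=C_0(d)$. Given a trajectory, mark each interval of $n\ge2$ consecutive bridges as \emph{open} with probability $1-e^{-V}$, independently. The marks are auxiliary and do not act on the particle. A junction is a \emph{renewal} if no open interval contains both of the bridges adjacent to it.

Let $\fc(s,s')$ be the measure of the marked trajectories which have a renewal with state $s$ at time $0$ and whose next renewal has state $s'$. Two consecutive junctions are both renewals with conditional probability at least $c$. Hence $\fc(s,s')\ge cW(\fb)$. Time reversal gives $\fc(s,s')=\fc(s',s)$.

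\smallskip
{\bf Step 2: The Markov property.}
Let $A$ and $B$ be chains of $m$ bridges meeting at the state $s$. Consider the subintervals of $AB$ which straddle the meeting point. The sum of $V$ over them telescopes, and the probability that none of them is open equals
$$\kappa_m\frac{W(A)W(B)}{W(AB)\,\pi(s)},\qquad\text{where }\ \kappa_m\downarrow\kappa=\exp\Big(-C_0\sum_{n\ge2}(n-1)\theta^n\Big).$$
Let $P_s$ be the law of a sequence of future bridges with cylinder probabilities $W(\cdot)/\pi(s)$, together with the marks of the intervals it contains. Multiply by $W(AB)$ and let $m\to\infty$. We find that the measure of marked trajectories, restricted to a renewal with state $s$ at time $0$, is $\kappa\pi(s)$ times the product of $P_s$ and its time reversal.

Given a renewal, the earlier renewals are determined by the marked past and the later ones by the marked future. Also, the shift to the next renewal preserves the measure. Hence, under $P_s$ and given the first $k$ pieces between renewals, the rest has law $P_{s_k}$, where $s_k$ is the state of the $k$-th renewal. So $(s_k)$ is the random walk with conductances $\fc$.

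\smallskip
{\bf Step 3: Second moment.}
Given the bridges, the open intervals are dominated by an independent family with probabilities $1-\exp(-2C_0\theta^n)$. In that family, consider the distance by which the intervals starting between junctions $0$ and $j$ overhang junction $j$. It is a Markov chain $O_{j+1}=\max(O_j-1,Y_j)$. The $Y_j\ge0$ are i.i.d., have exponential tails, and vanish with positive probability. So the return time of this chain to $0$ has exponential tails.

Thus, given the bridges, the probability that a piece starts at time $0$ and has $k$ bridges is at most $Ce^{-ck}$. By the Cauchy--Schwarz inequality and invariance, the integral of the squared diameter of a piece is at most $\sum_kCe^{-ck}k^2\int_R\diam^2d\hat\nu<\infty$.

\smallskip
{\bf Step 4: The limit theorem for the walk.}
The pairs $\eta_k=(\omega,s_k)$, taken modulo translations, form a stationary reversible Markov chain. It is ergodic by (A1), because the marks can be generated by an independent Bernoulli shift. The step $\xi=s_1-s_0$ is an antisymmetric square integrable function of $(\eta_0,\eta_1)$.

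By \cite[Theorem 2.1]{DFGW}, the partial sums of such a function converge under diffusive scaling to a Brownian motion, in measure with respect to $\eta_0$. The variance of the first coordinate is the squared $L^2$ distance from $\la\xi,e_1\ra$ to the gradients $g(\eta_1)-g(\eta_0)$. The covariance is scalar by isotropy.

\smallskip
{\bf Step 5: Return to the flow.}
By (A1) and (A2), almost every marked trajectory in $Q_\infty$ has renewals. By the ergodic theorem, the $k$-th one occurs at time $k\bar t+o(k)$, where $\bar t$ is $\int_{M_\infty}\tau_0\,d\hat\nu$ divided by the mass of the renewals. By Step 3, the $k$-th piece has diameter $o(\sqrt k)$. So it suffices to extend Step 4 to the walk with initial measure $f\,d\mu$, $f\ge0$. Dividing the variance by $\bar t$ then gives \eqref{var}.

For each $\omega$, the law of the marked future after the first renewal has the form $\sum_sf_sP_s$ with densities $f_s$. Replace each $f_s$ by its conditional expectation given the first $k$ pieces. The $L^1$ error tends to $0$ as $k\to\infty$. By Step 2, after these $k$ pieces the law becomes a mixture $\sum_sw_s(\omega)P_s$ with $\sum w_s\le\|f\|_1$. For such a mixture, convergence in probability follows from Step 4 by dominated convergence.
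\end{proof}

\section{Diffusion for the Poisson Lorentz gas}\label{sec:poisson}

\subsection{The main result}

\begin{theorem}\label{MAIN}
For every $d\ge3$ there is $\rho_0>0$ with the following property. If $0<\rho'\le\rho\le\rho_0$ and $0<\alpha\le1/200$, then \eqref{IP} holds with a deterministic $\sigma\in(0,\infty)$.
\end{theorem}

We obtain this from Theorem \ref{GEN}. Throughout the section $\rho'\le\rho$ and
$$\ell=\beta/\rho,$$
where $\beta=\beta(d)$ is small and $\rho_0$ is chosen after $\beta$. Thus $\gamma\to\infty$ as $\rho\to0$. Section \ref{sec:lower} deals with (A2) and the positivity of $\sigma$, and Section \ref{sec:tail} with (A3).

\subsection{Condition (A2) and a lower bound for $\sigma$}\label{sec:lower}

\begin{lemma}\label{lower}
If $0\le\rho'\le\rho\le\rho_0$, then (A2) holds and the infimum in \eqref{var} is positive.
\end{lemma}

\begin{proof}
{\it Step 1: Good states.}
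For $z\in\Z^d$, cell $z$ is the cube of diameter $\ell/100$ centred at $2\ell z$. On average it contains $N_0=c\beta\ell^{d-1}$ ball centres. An edge $\{z,z'\}$ of $\Z^d$ is \emph{good} if both cells contain between $N_0/2$ and $2N_0$ ball centres, and $99\%$ of the pairs with one ball in each cell are clear. A site is good if its $2d$ edges are good.

A given pair fails to be clear with probability at most $C\rho\ell=C\beta$. So a site is bad with probability at most $C\beta+o(1)$ as $\rho\to0$, and goodness has a bounded range of dependence. Fix $\beta$ so small that the $*$-connected clusters of bad sites have exponential tails, and that a site belongs to the infinite good cluster with probability at least $3/4$.

On a good edge, call a ball \emph{typical} if it is clear with $90\%$ of the balls of the opposite cell. At least $90\%$ of each cell is typical. So the typical clear partners of a typical ball make up at least $80\%$ of the opposite cell. A \emph{good state} is a clear pair $(a,b)$ of typical balls across a good edge.

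By (S1), the word $baba$ is a bridge from $(a,b)$ to $(b,a)$. Likewise $baba'b$ is a bridge from $(a,b)$ to $(a',b)$, if these are distinct good states on equal or perpendicular edges. Call these bridges \emph{short}. Two typical balls of one cell have a common typical clear partner. Two good edges at $z$ have a common typical ball in cell $z$. Hence any two good states on the edges at a good site $z$ are joined by at most $C$ short bridges on these edges.

\smallskip
{\it Step 2: Short bridges are not too rare.}
For good $z$, let $r_z$ be the maximum of $1/W(\fb)$ over the short bridges on the edges at $z$. Put $r_z=0$ for bad $z$. We claim that $\E r_z^2<\infty$.

Prolong $\fb$ by $k\ge1$ letters at each end, going back and forth across the same edge through good states. This can be done in at least $(0.4N_0)^{2k}$ ways. For each such word, choose the endpoints in caps of fixed size facing the neighbouring balls. The minimizer is then regular. By Lemma \ref{dist}(d), these trajectories have total measure at least $c_*\fp^k$, where $\fp=(c\beta)^2$ does not depend on $\rho$.

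By (S1) and (S2), both ends of $\fb$ are junctions unless, counting from one of them, $\max(G_j,G_{-1-j})>\gamma^{j+1}/16$ for some $j\ge k$. Let $Y_k$ be the measure of the turns with this last property in cell $z$ and its neighbours. Then $W(\fb)\ge c_*\fp^k-2Y_k$, and $\E Y_k\le C_*\gamma^{-k/5}$ by \eqref{cost}. Thus
$$\PP(r_z>C_*\fp^{-k})\le C_*\gamma^{-k/5}\fp^{-k}.$$
The claim follows once $\gamma^{1/5}>\fp^{-3}$. In particular $r_z<\infty$. The good states of the infinite cluster lie in $Q_\infty$, so (A2) holds.

\smallskip
{\it Step 3: The energy.}
Fix $g$, and let $\mathcal E$ be the expectation in \eqref{var}. Let $\mathcal E_z$ be the double sum in \eqref{var} with $s$ ranging over cell $z$ and its neighbours. Then $\E\mathcal E_z\le C_*\mathcal E$. Let $R_z$ be $\sqrt d$ plus the largest diameter of a bad cluster $*$-adjacent to $z$.

With probability at least $1/2$, both $0$ and $Ne_1$ lie in the infinite good cluster. In that case follow the segment between them, and go around each bad cluster along its outer boundary, which is connected \cite{Ti}. This gives a path of good sites $z$, each within $R_z$ of the segment. Summing the increments of $\la s,e_1\ra+g(s)$ along short bridges, we get
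$$\ell N\le C\sum_z\mathbf 1\{\dist(z,[0,Ne_1])\le R_z\}\,(r_z\mathcal E_z)^{1/2}$$
for $N$ large in terms of $\|g\|_\infty$. Take expectations and use stationarity:
$$c\ell\le\E\big[R_0^d(r_0\mathcal E_0)^{1/2}\big]\le C_*\big(\E R_0^{2d}r_0\big)^{1/2}\mathcal E^{1/2}.$$
Hence $\mathcal E\ge c_*$, uniformly in $g$.
\end{proof}

\subsection{Condition (A3)}\label{sec:tail}
A particle which travels far keeps entering unexplored territory. We show that each time it does so, it has a fair chance of meeting scatterers which force a junction. The difficulty is that the explored region might grow only by very thin slivers. A new ball in such a sliver can only be grazed, and it sends the particle back into the explored region. The rim of a lens, however, can reach under the trajectory and send the particle outwards. This is the content of the next lemma, proved in Appendix \ref{appB}.

For a unit vector $e$, put $\mathcal V=\{v\in\Sp:|v-e|<1/4\}$.

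\begin{lemma}\label{lens}
Fix a ray issued from a point $q$. There are a set $\mathcal N\subset\Sp$ of measure at least $c$ and an injective map $(b,n)\mapsto\Lambda_{b,n}$ into the set of lenses, defined for $n\in\mathcal N$ and almost every $b$ such that $B(b)$ meets the ray and $q\notin B(b)$, with the following properties.
\begin{enumerate}
\item[(a)] $\Lambda_{b,n}\subset B(b)$.
\item[(b)] The ray first meets $\Lambda_{b,n}$ at its point closest to $b$, and is reflected with a velocity in $\mathcal V$.
\item[(c)] The pullback of the measure $dz\,du$ on lenses is at least $c_*\,db\,dn$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{tail}
If $0<\rho'\le\rho\le\rho_0$, then $\hat\nu(x\in R:\diam(x)>4L)\le C_*L^{-3}$.
\end{lemma}

\begin{proof}
Let $L$ be large. Let $\hat\PP$ be the normalization of $\hat\nu$, with the initial scatterer at the origin, and let $\hat\E$ be its expectation. Let $\mathcal F_i$ be generated by $x$, the path up to $q_i$ and the scatterers hit up to then. Call these scatterers \emph{known}. Given $\mathcal F_i$, the other scatterers form a Poisson process on the set of those which avoid the path. Put
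$$h=(d+3)\log L,\qquad K=\lceil80\log L/\log\gamma\rceil .$$

{\it Step 1: Patterns.}
A \emph{pattern} is a sequence of $2K+3$ collisions with balls such that consecutive balls are clear, the $2K+1$ inner collisions are turns, and the middle turn is symmetric. Let $\mathcal G_i$ be the event that collision $i+1$ is with a lens and the next $2K+3$ collisions form a pattern.

Let $e$ range over $\pm e_1,\dots,\pm e_d$, and call $\la\cdot,e\ra$ the \emph{height}. Say that $b$ is \emph{$r$-shadowed} by $z$ if
$$|b-z|+2\la b-z,e\ra\le r .$$
We discard three events, each of probability at most $C_*L^{-3}$.
\begin{enumerate}
\item[(i)] Time $0$ is the turn $t_0$, and $G_j>(L+|j|)^{25}$ for some $j\in\Z$.
\item[(ii)] $\tau_i>\log^2L$ for some $0\le i\le2L^3$.
\item[(iii)] There are distinct centres of scatterers $z_0,\dots,z_k$, with $|z_0|\le3L$ and $z_1,\dots,z_k\ne0$, each $12$-shadowed by the previous one, such that $\la z_k-z_0,e\ra\ge h$.
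\end{enumerate}
For (i) use \eqref{cost}, and for (ii) use the exponential tail of $\tau_0$. For (iii), note that $\exp\la b,e\ra$ is integrable over $\{|b|+2\la b,e\ra\le12\}$. So the expected sum of $\exp\la z_k-z_0,e\ra$ over all chains is at most $C_*L^d\sum_k(C\rho)^k$, and Markov's inequality applies.

Suppose that $x\in R$ and that $\mathcal G_i$ occurs for some $i\le L^3$. Then the middle turn of the pattern is a junction. Indeed, (S1) covers the $K$ nearest blocks on each side. A block at distance $k\ge K$ costs at most $(3L^3+k)^{25}\le\gamma^{k+1}/16$, so (S2) covers it.

Let $I$ be the first index with $|q_I|>L$. By Kac's formula, the points of $R$ whose first bridge has more than $L^3$ collisions have measure at most $C_*L^{-3}$. By (ii), a pattern given by $\mathcal G_i$ with $i<I\le L^3$ ends before the particle reaches distance $2L$. So it remains to bound, for each $e$, the probability of the event
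$$\mathcal B=\{I\le L^3,\ \la q_I,e\ra\ge L/d,\ \text{no $\mathcal G_i$ with $i<I$ occurs}\}\setminus(\text{(ii)}\cup\text{(iii)}).$$

{\it Step 2: Much new volume is explored near the top.}
Let $H_i$ be the maximal height of a known centre at collision $i$. Let $U_i$ be the set of $b$ such that
\begin{itemize}
\item $B(b)$ avoids the path up to $q_i$ and meets the ray leaving $q_i$;
\item $b$ is not $6$-shadowed by any known centre;
\item $\la b,e\ra\ge H_i-h-2$.
\end{itemize}
This set is $\mathcal F_i$-measurable. Let $X_i$ be the volume of those $b\in U_i$ for which $B(b)$ meets link $i$. We claim that on $\mathcal B$
\begin{equation}\label{swept}
\sum_{i<I}\min(X_i,1)\ge cL/\log^4L .
\end{equation}

Call a scatterer \emph{exposed} if, when first hit, it is not $12$-shadowed by a previously known one. Let $z$ set a new record for $H_i$. Following shadows backwards, we reach an exposed scatterer $z_0$ which is hit no later than $z$. By (iii), its height is at most $h$ below that of $z$. In particular, it is at most $h$ below the record at its own discovery. Successive records differ by at most $\log^2L+2$. So there are $cL/\log^2L$ such scatterers $z_0$ whose heights exceed $10$ and differ pairwise by more than $10$.

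Let $y$ be the point where $z_0$ is first hit, and let $|b-y|<1$. If link $i$ is the first to meet $B(b)$, then $b\in U_i$. This is because $|b-z_0|\le2$ and the function defining shadows is $3$-Lipschitz. Hence $\sum_{i<I}X_i\ge cL/\log^2L$. Since $X_i\le C\log^2L$ by (ii), \eqref{swept} follows.

\smallskip
{\it Step 3: Exploration produces patterns.}
We show that
\begin{equation}\label{chance}
\hat\PP(\mathcal G_i\,|\,\mathcal F_i)\ge L^{-1/2}\,\hat\E(X_i\,|\,\mathcal F_i).
\end{equation}
For $b\in U_i$, no known scatterer meets $B(b)$. So, once the particle has entered $B(b)$, it reaches the point of the ray closest to $b$ with probability at least $c$. The lenses $\Lambda_{b,n}$ avoid the earlier path. By Lemma \ref{lens} and the Mecke formula, collision $i+1$ is with such a lens with conditional probability at least $c_*\hat\E(X_i|\mathcal F_i)$.

Condition on this. The particle leaves $y=q_{i+1}$ with a velocity $v\in\mathcal V$. If a known centre $z$ were within distance $1$ of $y+tv$, $t\ge0$, then
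$$|b-z|+2\la b-z,e\ra\le6+t(1-2\la v,e\ra)\le6,$$
contrary to $b\in U_i$. So the outgoing ray meets no known scatterer. Moreover, the known scatterers and the path lie below the height $\la y,e\ra+h+4$.

We now prescribe balls $b_1,\dots,b_{2K+3}$. The first is hit after a flight of length in $[2h+2\ell,2h+3\ell]$, and each later one after a flight of length in $[2\ell,3\ell]$. Each is placed so that the outgoing velocity lies in $\mathcal V$ and differs from the incoming one by at least $1/8$. At every step this leaves a volume at least $c\ell$ for the centre.

We make an exception in the middle. The ball $b_{K+2}$ is hit after a flight of length in $[1.1\ell,1.2\ell]$ with some velocity $v'\in\mathcal V$. It is placed so that the particle returns to $b_{K+3}:=b_{K+1}$ and leaves it with a velocity $v''\in\mathcal V$, $|v''-v'|\ge1/8$. For this, the returning particle has to hit a spot of area at least $c$ on $b_{K+1}$, where the normal is close to $(v'+v'')/|v'+v''|$. This leaves a volume at least $c_*$ for $b_{K+2}$.

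All these balls lie far above the earlier path and the known scatterers. Each of them is at distance at least $c\ell$ from the links not incident to it. Suppose that no other unknown centre lies within distance $5$ of the new links. Then the particle follows the prescribed path, and this path is a pattern. By the Mecke formula, this has probability at least
$$c_*(c\rho\ell)^{2K+1}e^{-C\rho(h+K\ell)}\ge c_*L^{-C\rho}\,\fp_1^{K},$$
where $\fp_1>0$ depends only on $d$, since $\rho\ell=\beta$. By the choice of $K$, the last expression exceeds $c_*L^{-1/3}$ if $\rho_0$ is small. This proves \eqref{chance}.

\smallskip
{\it Step 4: Conclusion.}
Put $m=2K+4$. The event $\mathcal G_i$ is not $\mathcal F_{i+m}$-measurable, because clearness involves scatterers which have not been hit. Let $\mathcal G_i'\in\mathcal F_{i+m}$ be the event that the path is one of those prescribed in Step 3. That step proves \eqref{chance} for $\mathcal G_i'$ as well. With $\lambda=L^{-1/2}/4$, we get
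$$\hat\E\big(2^{-\mathbf 1_{\mathcal G_i'}}e^{\lambda\min(X_i,1)}\,\big|\,\mathcal F_i\big)\le1+2\lambda\hat\E(X_i|\mathcal F_i)-\tfrac12\hat\PP(\mathcal G_i'|\mathcal F_i)\le1 .$$
The products of these variables along each residue class modulo $m$ are therefore supermartingales. By \eqref{swept} and the maximal inequality, at least $L^{0.4}$ of the events $\mathcal G_i'$, $i<I$, occur on $\mathcal B$, except with probability $O(e^{-L^{0.4}})$.

When $\mathcal G_i'$ occurs, let $O_i$ be the $5$-neighbourhood of the links between the prescribed balls. Its volume is at most $CK\ell$, and it contains no known centre other than theirs. If it contains no unknown centre, then $\mathcal G_i$ occurs. The set $O_i$ lies between the heights $H_i+\ell$ and $H_{i+m}+6$. So the sets $O_i$ of occurrences at least $m$ steps apart are disjoint.

Select such occurrences successively, and let $N_i$ be the number of centres in $O_i$ which are unknown at time $i+m$. It remains to show that some $N_i$ vanishes. Reveal the scatterers centred in $O_i$ at time $i+m$, in addition to the exploration. Both operations are adapted, so the scatterers not yet revealed still form a Poisson process on the unexplored set. Hence each selected $N_i$, given the enlarged past, is Poisson with mean at most $C\rho K\ell$. It vanishes with conditional probability at least $e^{-C\beta K}\ge L^{-0.1}$, if $\rho_0$ is small. The probability that $L^{0.4}/m$ selected occurrences all fail is at most $\exp(-L^{0.3}/(2m))$. Thus $\hat\PP(\mathcal B)=O(L^{-3})$.
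\end{proof}

\subsection{Proof of Theorem \ref{MAIN}}
For small $\rho$, the unit lattice cubes meeting no scatterer contain an infinite cluster whose complement has only bounded components. So $Q_\infty$ exists and is unique. Condition (A1) follows from Theorem \ref{ERG} below, (A2) from Lemma \ref{lower}, and (A3) from Lemma \ref{tail}. Theorem \ref{GEN} gives \eqref{IP}, and Lemma \ref{lower} gives $\sigma>0$. \qed

\section{Ergodicity}\label{sec:erg}

\begin{theorem}\label{ERG}
Let $\rho>0$ and $\rho'\ge0$ be arbitrary. Let $f(\omega,x)\in\{0,1\}$ be invariant under translations and under $T$. Then for almost every $\omega$, the function $f(\omega,\cdot)$ is almost everywhere constant on the collision space of each component of $Q$. In particular, if $Q$ has a unique unbounded component, then $T$ is ergodic on $(M_\infty,\hat\nu)$.
\end{theorem}

The last assertion follows from the first and the ergodicity of the Poisson process. In this section constants may depend on the parameters, on $\omega$ and on the set $U$ below. A path is \emph{singular} at a point where it is tangent to a face or which lies on two faces. We put $\bar d=\dim M=2d-2$.

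\subsection{Typical configurations}
Almost every $\omega$ has the following three properties.

\smallskip
(G1) \emph{Non-singular trajectories of bounded length in a bounded region have a bounded number of collisions.}

Almost surely, the spheres through any point have linearly independent normals. So scatterers with a common point have a common interior point. This implies the non-degeneracy condition of \cite{BFK}, under which the number of collisions is locally bounded in terms of the number of convex bodies and the non-degeneracy constant. The bound applies to lenses, since their rims can be rounded off without affecting a given non-singular trajectory.

\smallskip
(G2) \emph{For large $r$, every segment of length $\log^2r$ within distance $r$ of the origin passes at distance less than $1/2$ from the centre of a ball.}

This follows from the Borel--Cantelli lemma.

\smallskip
For the third property, let $r\in\{\eps,2\eps,4\eps,\dots\}$ with $r\le\sqrt\eps$. Let $G(\eps,r)$ be the set of $(q,v)$ such that $q$ is within $C\eps$ of the sphere of a face $a$, $|\la v,q-a\ra|\le C\eps/r$ and, if $r<\sqrt\eps/2$, $q$ is within $Cr$ of the sphere of a second face. Here $C$ is a large absolute constant. The expected Liouville measure of $G(\eps,r)$ per unit volume is $O(\eps^2)$ if $r<\sqrt\eps/2$, and $O(\eps^{3/2})$ otherwise. Hence
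$$Y(\delta,t_0)=\delta^{-1}\sum_{k\ge t_0}\sum_rr^{-1}\vol\big(G(\delta e^{-\sqrt k},r)\cap\{|q|\le2k\}\big)$$
has expectation $O(\sum_{k\ge t_0}k^de^{-\sqrt k})$, uniformly in $\delta$. Fatou's lemma gives:

\smallskip
(G3) $\lim_{t_0\to\infty}\liminf_{j\to\infty}Y(2^{-j},t_0)=0$.

\subsection{Finite time leaves}
Fix a point of $M$. Near it, use canonical coordinates $(p,u)$, where $p$ is the projection of $q$ to the tangent plane and $u\,dp=\la v,dq\ra$. Then $d\nu=dp\,du$. Let $U$ be a small closed cube around this point, on which $c_0$, $\tau_0$ and $\tau_{-1}$ are bounded below.

For $x\in U$, let $L_N^+(p)$ be the length of the regular trajectory from $q(p)$ to $q_N(x)$ with the itinerary of $x$. The initial conditions of these trajectories form the graph $W_N^+(x)$ of $-\nabla L_N^+$. In the same way, the past defines the graph $W_N^-(x)$ of $\nabla L_N^-$. By the second variation formula \eqref{hess}, the Hessian of $L_N^+$ on the sphere lies between $c_0/2$ and $c_0/2+1/\tau_0$. Thus, if $U$ is small,
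\begin{equation}\label{cones}
c\le\nabla^2L_N^\pm\le C
\end{equation}
as long as the graphs stay in $U$. Minimizing $L_N^-+L_N^+$, we see that $W_N^-(x)$ and $W_N^+(y)$ intersect whenever both are defined over balls of radius $C|x-y|$.

\begin{lemma}\label{leaves}
For every $\eta>0$ there are compact semialgebraic sets $S^\pm\subset U$, a sequence of numbers $\delta\to0$, and sets $Z_\delta\subset U$ with $\nu(Z_\delta)\le\eta\delta$, such that the following holds.
\begin{enumerate}
\item[(a)] For $x\notin Z_\delta\cup S^\pm$ and all $N$, the leaf $W_N^\pm(x)$ is defined over the ball of radius $\min(\delta,c\dist(x,S^\pm\cup\partial U))$ around $p(x)$. For each fixed link, its margin is bounded below on these leaves, uniformly in $N$.
\item[(b)] Outside a closed semialgebraic set of dimension at most $\bar d-2$, the sets $S^+$ and $S^-$ are disjoint smooth hypersurfaces. Each tangent space of $S^\pm$ there contains a subspace $du=\mp B\,dp$ with $c\le B\le C$.
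\end{enumerate}
The constants do not depend on $\eta$.
\end{lemma}

\begin{proof}
Let $S^\pm$ be the set of $x\in U$ whose future, respectively past, becomes singular within time $t_0+2$. It is compact, and semialgebraic by (G1).

For a fixed itinerary before the first singularity, the map from $x$ to the line carrying the last link is a local diffeomorphism. Up to codimension two, the lines tangent to a sphere, or meeting the intersection of two spheres, form a smooth hypersurface. Its tangent space contains all the variations which fix the singular point. These variations pull back to a subspace $du=\mp B\,dp$ with $c\le B\le C$, as in \eqref{cones}. Two such subspaces of opposite signs span $\R^{\bar d}$, so $\dim(S^+\cap S^-)\le\bar d-2$. This proves (b).

For (a), parametrize the trajectories of $W_N^+(x)$ so that they all reach $q_N(x)$ at the same time as $x$. A variation field $J(t)$ in this family is orthogonal to the velocity and vanishes at the final time. The function $|J|^2$ is continuous, it is convex on each link, and its derivative jumps by at least $2c_i|J|^2$ at collision $i$. (This is the infinitesimal form of the proof of Lemma \ref{contr}.) So $|J|^2$ is convex and non-increasing.

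Let $t$ be large and $s=\log^2(2t)$. We have $\sum c_i\ge1/(2s)$ during $[t+s,t+2s]$, since otherwise the path would stay within $1/2$ of a segment, contrary to (G2). Convexity now gives $|J(t)|^2\ge2|J(t+2s)|^2$. Consequently, over a ball of radius at most $\delta$, the trajectories of the leaf stay within
$$\eps_k=C_1\delta e^{-\sqrt k}$$
of the trajectory of $x$ during $[k-1,k+1]$.

Consider a limit of such trajectories. By \eqref{cones}, its initial condition lies in $U\setminus S^+$. Suppose that it first becomes singular at a point $P$, at a time $t\in[k,k+1]$. Then $k\ge t_0$. Write $\eps=\eps_k$. Let $r_0$ be the minimum of $\sqrt\eps$ and the distance from $P$ to a second face. We claim that, for some $r$, the orbit of $x$ lies in $G(\eps,r)$ during $[t-r/2,t]$.

If $r_0\le8\eps$, this is clear with $r=\eps$. Otherwise choose $r$ with $r\le r_0<2r$. During $[t-r/2,t]$ the limit path is a segment tangent to a face at $P$. The orbit of $x$ is $\eps$-close to it and can hit only this face, at most once. So it has a straight piece of length at least $r/4$, whose direction is within $C\eps/r$ of that of the segment. Reflection preserves the modulus of the normal velocity, and $r\le\eps/r$. The claim follows.

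Let $Z_\delta$ consist of the singular points and of those $x$ which, for some $k\ge t_0$ and some $r$, spend time $r/2$ in $G(\eps_k,r)$ during $\pm[k-1,k+1]$. Returns to $U$ are separated by a time at least $c$. So the invariance of $\mu$ gives $\nu(Z_\delta)\le C\delta\,Y(C_1\delta,t_0)$. By (G3), this is at most $\eta\delta$ for large $t_0$ and suitable $\delta\to0$.

For $x\notin Z_\delta$, every limit path is regular. The implicit function theorem therefore continues the leaf over the whole ball. Compactness bounds the margins from below.
\end{proof}

From now on $W_N^\pm(x)$ means the leaf over the ball in Lemma \ref{leaves}(a).

\begin{lemma}\label{hopf}
Suppose that $f$ takes two different constant values on the sets $X,Y\subset U\setminus Z_\delta$. Then, as $N\to\infty$,
$$\nu\otimes\nu\{(x,y)\in X\times Y:\ W_N^-(x)\cap W_N^+(y)\ne\emptyset\}\to0 .$$
\end{lemma}

\begin{proof}
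For almost every point, $m_i\ge i^{-2}$ for large $|i|$, by \eqref{margin}. Also, the products of the $\lambda_j$ grow exponentially in both directions of time, by the ergodic theorem. By Lemma \ref{contr}, almost every point is determined by its itinerary. So $f$ can be approximated in $\hat\nu$-measure by functions of $\omega$ and finitely many $a_i$. Composing these with powers of $T$, we find functions $f_m^+$ of finitely many $a_i$ with $i\ge0$, and $f_m^-$ of finitely many $a_i$ with $i\le0$. Both take values in $\{0,1\}$ and converge to $f$ almost everywhere.

Let $z$ be the intersection point of the two leaves. The map $(x,y)\mapsto(z,q_0(x),q_0(y))$ is injective. In endpoint coordinates it is a permutation. By Lemma \ref{dist}(b), its Jacobian is
$$\frac{D(z^-)}{D(x^-)}\cdot\frac{D(z^+)}{D(y^+)}\cdot\frac1{\det S_0(z)} .$$
The last factor is bounded below. So is the second, by a positive function of $y$ alone. Indeed, by Lemma \ref{contr} there is $i_0=i_0(y)$ such that $\Theta\le c$ for the parts of $y$ and $z$ beyond collision $i_0$. The first $i_0+1$ links of $z$ have margins bounded below, by Lemma \ref{leaves}(a), and bounded lengths, by (G2). Now apply Lemma \ref{dist}(a,b). The first factor is treated in the same way.

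If the lemma fails, then for infinitely many $N$ there are sets of intersecting pairs, of measure at least $c$, on which the Jacobian is at least $c$. If $m$ is large, and $N$ is large in terms of $m$, half of these pairs satisfy
$$f_m^-(z)=f_m^-(x)\ne f_m^+(y)=f_m^+(z).$$
Hence $\nu(U\cap\{f_m^-\ne f_m^+\})$ does not tend to $0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{ERG}}
Choose constants $1\gg\lambda_0\gg\lambda_1\gg\lambda_2\gg\lambda_3\gg\lambda_4>0$, each small in terms of the previous one and of \eqref{cones}. They do not depend on $\eta$. Tile a compact cube in the interior of $U$ by cubes of side $\lambda_1\delta$. Call a tile \emph{tame} if, in the ball of radius $C\delta$ around it,
\begin{itemize}
\item $Z_\delta$ has measure at most $(\lambda_4\delta)^{\bar d}$;
\item one of the sets $S^\pm$ is absent, and the other is either absent or within $\lambda_2\delta$ of one of its tangent hyperplanes.
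\end{itemize}

The first condition fails for at most $C\eta\delta^{1-\bar d}$ tiles. For the second, recall that the part of a $k$-dimensional semialgebraic set in a ball of radius $\zeta\ge\delta$ is covered by $O((\zeta/\delta)^k)$ balls of radius $\delta$ \cite{YC}. So $O(\zeta\delta^{1-\bar d})$ tiles are close to $S^\pm$ and within $\zeta$ of the exceptional set of Lemma \ref{leaves}(b). For fixed $\zeta$ and small $\delta$, all the other tiles satisfy the second condition. Thus at most $(C\eta+o(1))\delta^{1-\bar d}$ tiles are not tame.

Consider a tame tile, with $S^-$ absent, say. Let $\Sigma$ be the slab of half-width $2\lambda_2\delta$ around the hyperplane, or the empty set if $S^+$ is also absent. Let $\mathfrak B$ be the ball of radius $\lambda_0\delta$ around the tile. Take a ball of radius $\lambda_3\delta$ centred in $\mathfrak B\setminus\Sigma$. For any two of its points $x,y\notin Z_\delta$, the leaves $W_N^-(x)$ and $W_N^+(y)$ intersect. By Lemma \ref{hopf}, $f$ is constant on this ball outside $Z_\delta$. By chaining overlapping balls, $f$ is constant outside $Z_\delta$ on each component of $\mathfrak B\setminus\Sigma$.

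If $\Sigma$ meets the tile or one of its neighbours, then the two constants agree. To see this, note that by Lemma \ref{leaves}(b) the hyperplane is a level set of $\la w,u+Bp\ra$, where $|w|=1$ and $c\le B\le C$. By \eqref{cones}, this function increases at rate at least $c$ along $W_N^-(x)$ when $p$ moves in the direction $w$. So the leaf of any $x\notin Z_\delta$ near the tile reaches a point of $\mathfrak B$ on the other side, at distance $\lambda_1\delta$ from $\Sigma$. It meets $W_N^+(y)$ for every $y\notin Z_\delta$ within $\lambda_3\delta$ of that point. Lemma \ref{hopf} applies again.

Thus each tame tile has a value which $f$ takes on $90\%$ of that tile and on $90\%$ of each neighbouring tile. In particular, adjacent tame tiles have the same value. Let $f_\delta$ equal this value on tame tiles and $0$ elsewhere. By the Lebesgue density theorem, $f_\delta\to f$ in $L^1$. The total variation of $f_\delta$ is at most $C\eta+o(1)$. Since $\eta$ is arbitrary, $f$ has zero variation. So $f$ is locally constant on $M$, modulo null sets.

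Extend $f$ along the flow to $Q\times\Sp$. It is locally constant near every point whose next or previous collision is not singular. The remaining points form a closed, locally semialgebraic set. It has codimension at least two, because the variations of a line which fix one or the other of two distinct points span all variations. Such a set does not disconnect a component of $Q\times\Sp$. \qed

\appendix

\section{The length functional.}\label{appA}

\begin{proof}[Proof of Lemma \ref{dist}]
Let $P_i$ be the orthogonal projection on $v_i^\perp$. For displacements $\xi_i\perp n_i$ with $\xi_0=\xi_N=0$, the second variation of the length is
\begin{equation}\label{hess}
\mathcal H(\xi)=\sum_{0<i<N}c_i|\xi_i|^2+\sum_{0\le i<N}\frac{|P_i(\xi_{i+1}-\xi_i)|^2}{\tau_i}.
\end{equation}
If $\xi_0\ne0$, one adds $c_0|\xi_0|^2/2$. The length $L(q_0,q_N)$ is a generating function of $T^N$, so $D=|\det\partial^2L/\partial q_0\partial q_N|$. For a single link this equals $c_0c_1\tau_0^{1-d}/4$. Eliminating the inner variables one at a time gives
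\begin{equation}\label{hill}
D(y)=\frac1{\det\mathcal H}\prod_{0\le i<N}\frac{c_ic_{i+1}}{4\tau_i^{d-1}}.
\end{equation}
This proves (d), since $\mathcal H\le3$ in that case.

(a) We have $|\Delta\tau_i|\le\delta_i$ and $|\Delta v_i|\le2\delta_i/m_i$. The distances in the definition of $m_i$ change by at most $\delta_i$, and $c_i,c_{i+1}$ change by at most $C\delta_i/m_i$. This gives the first assertion. If $\Theta\le c$, then $|v_i'-v_{i-1}'|\ge c_i/2$. So each $q_i'$ lies on its sphere, the reflection law holds, and $y'$ is regular.

The logarithm of the product in \eqref{hill} changes by $O(\Theta)$. Identify $n_i^\perp$ with $(n_i')^\perp$ by a rotation which is within $C|\Delta q_i|$ of the identity. Then $\mathcal H'-\mathcal H$ is a sum of forms, the $i$-th of which involves only $\xi_i,\xi_{i+1}$ and has norm at most $C\delta_i/m_i^2$. Every convex combination $\mathcal H_s$ of $\mathcal H$ and $\mathcal H'$ dominates $\sum c_i|\xi_i|^2/2$. Hence
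$$\Big|\frac d{ds}\log\det\mathcal H_s\Big|=\big|\operatorname{tr}\mathcal H_s^{-1}(\mathcal H'-\mathcal H)\big|\le C\Theta .$$

(b) Let $S_j(\xi_j)$ be the minimum of $\mathcal H$ over the other variables. This is a Schur complement, so $\det\mathcal H=\det\mathcal H^-\det\mathcal H^+\det S_j$, and \eqref{hill} gives the identity. The lower bound on $S_j$ is clear. For the upper bound, set the other variables equal to $0$.

(c) The form $S_j(\tilde y)$ is the same minimum over a smaller space, which gives the first inequality. Let $\xi$ be the minimizer for $y$. For $i\ge j$, let $F_i$ be the part of \eqref{hess} coming from link $i$ and all that follows it. Comparing with the choice $\xi_{i+1}=\xi_{i+2}=\dots=0$, we get $F_i\le|\xi_i|^2/\tau_i$. Hence, for $i>j$,
$$F_{i-1}\ge c_i|\xi_i|^2+F_i\ge(1+c_i\tau_i)F_i .$$
At a turn $c_i\tau_i\ge1$. Let $t$ be the $k$-th turn after $j$. Setting $\xi_i=0$ for $i>t$ adds at most
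$$|\xi_t|^2/\tau_t\le c_t|\xi_t|^2\le F_{t-1}\le2^{1-k}F_j$$
to the minimum. The other side is treated in the same way.
\end{proof}

\section{Placing a lens inside a ball}\label{appB}

\begin{proof}[Proof of Lemma \ref{lens}]
Let $v$ be the direction of the ray, and put
$$\mathcal N=\Big\{\frac{v'-v}{|v'-v|}:\ v'\in\mathcal V,\ |v'-v|\ge\frac1{10}\Big\}.$$
For $n\in\mathcal N$ we have $\la v,n\ra\le-1/20$ and $v'=v-2\la v,n\ra n$. So $v'$ is a Lipschitz function of $n$, and $\mathcal N$ has measure at least $c$.

Write $b=y+(1-\eps)w$, where $y=q+sv$, $0<\eps<1$, and $w\perp v$ is a unit vector. Let $w'$ be the normalized projection of $w$ on $n^\perp$. The projection $v^\perp\to n^\perp$ has its singular values in $[1/20,1]$. So $\la w,w'\ra\ge1/20$, and $w\mapsto w'$ is uniformly bi-Lipschitz. Define $\Lambda_{b,n}=\Lambda(z,u)$ by
$$\varphi=\alpha(1-\eps/2),\qquad u=n\cos\varphi+w'\sin\varphi,\qquad z=y-n+u\cos\alpha .$$
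Since $\varphi<\alpha$, the point $y$ lies on a face of this lens, with outer normal $n$. This proves (b). The lens determines $s,n,u$, and hence $b$, so the map is injective. Property (c) follows from
$$dz\,du=|\la v,n\ra|\,ds\,dn\,\sin^{d-2}\varphi\,d\varphi\,dw',\qquad db=(1-\eps)^{d-2}\,ds\,d\eps\,dw .$$

For (a), put $u^\perp=w'\cos\varphi-n\sin\varphi$. The rim point $y_0=z-u^\perp\sin\alpha$ satisfies $|y_0-y|\le\alpha\eps/2$. The inner normals of the two faces at $y_0$ are $N_\pm=u^\perp\sin\alpha\pm u\cos\alpha$. Every point $x$ of the lens satisfies
$$\la x-y_0,N_\pm\ra\ge|x-y_0|^2/2 .$$
The vector $w$ lies in the plane of $u$ and $u^\perp$, and $\la w,u^\perp\ra\ge1/20-\alpha\ge9\alpha$. Thus $w=\kappa_+N_++\kappa_-N_-$ with $\kappa_++\kappa_-\ge9$ and $|\kappa_+-\kappa_-|\le2$. Both coefficients are positive, so $\la x-y_0,w\ra\ge2|x-y_0|^2$. This says that the lens lies in the ball of radius $1/4$ centred at $y_0+w/4$. Finally,
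$$|y_0+w/4-b|\le\alpha\eps/2+|3/4-\eps|\le3/4,$$
so this ball is contained in $B(b)$.
\end{proof}

\end{document}
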